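# The best low-degree estimator in linear regression: Optimality of message passing up to linear degree and sharp thresholds over sparse balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** For linear regression with $n$ samples, $N$ parameters and a Gaussian design, both the risk of the optimally tuned Lasso and the Bayes risk are known exactly. The smallest risk attainable by an efficient estimator is not. It is conjectured to equal the risk of Bayes approximate message passing (AMP).

We prove this conjecture for polynomial estimators of degree up to a constant times $N$. The lower bound holds for every i.i.d. prior with finite variance and every noise level, including zero, and follows from an explicit finite-sample inequality. It determines the low-degree counterpart of the Donoho–Tanner curve. For binary signals of sublinear sparsity $k$, it gives the sharp sample threshold $2(k+\sigma^2)\log(N/k)$.

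The proof is an induction on the degree. We strengthen the lower bound so that it survives reweighting by the square of a polynomial, and show that each additional degree gains at most one step of state evolution.

## 1 Introduction

We observe $X\in\mathbb R^{n\times N}$ and
$$y=X\theta^\star+\sigma z, \tag{1}$$
where the $X_{ij}$ are i.i.d. $\mathcal N(0,1/n)$, $z\sim\mathcal N(0,I_n)$ and $\sigma\ge0$. When $n/N\to\delta$, the Lasso behaves like soft thresholding applied to $\theta^\star$ in Gaussian noise [5]. Miolane and Montanari [18] proved that this description is uniform over the regularization parameter and over sparse balls. They deduced that data-driven tuning attains the best Lasso risk, and compared that risk with the Bayes risk.

The Bayes risk is not known to be attainable efficiently in general. The comparison therefore leaves a basic question open: how far can an efficient method improve on the tuned Lasso?

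There is a precise conjectured answer [6, 7, 16]. Suppose the entries of $\theta^\star$ are i.i.d. copies of $\Theta$. Let $\mathrm{mmse}(\tau^2)$ be the Bayes risk for estimating $\Theta$ from $\Theta+\tau Z$, with $Z\sim\mathcal N(0,1)$, and consider the equation
$$\tau^2=\sigma^2+\frac1\delta\,\mathrm{mmse}(\tau^2). \tag{2}$$
Bayes AMP attains the risk that corresponds to its largest solution [4, 10]. The Bayes risk can correspond to a much smaller solution [2, 23]. The conjecture is that no efficient estimator gets past the largest one.

We prove this in the low-degree model, where estimators are polynomials in $(X,y)$. In the usual heuristic interpretation, degree $D$ stands for running time $e^{D}$, up to logarithmic factors in the exponent [27]. Our bound holds up to degree $cN$, so it reaches the scale of exhaustive search.

Section 2 discusses earlier work. Section 3 states the results, and Section 4 applies them to sparse balls and to sublinear sparsity. Section 5 derives the main inequality from two propositions, which are proved in the appendices.

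## 2 Related work

For model (1), Bayes AMP is known to be at least as accurate as convex separable penalties, under the conditions of [6], and as first-order methods run for a bounded number of iterations [7]. For sparse binary signals, Gamarnik and Zadik [13] found landscape evidence of hardness. Bandeira et al. [1] proved a low-degree bound for a related testing problem. Their constant matches the algorithmic constant $2$ for recovery only when $k=N^{o(1)}$.

Lower bounds for polynomial estimators were introduced by Schramm and Wein [25] and sharpened by Sohn and Wein [26]. Montanari and Wein [19] proved that AMP is optimal among polynomials of bounded degree in rank-one matrix estimation. Li [17] reached growing degree. The closest result to ours is that of Fu, Jones, Sohn and Wein [12], who reach degree $o(n)$ in the spiked Wigner model.

In these rank-one models the data are a signal plus independent Gaussian noise. Regression does not have this form, because $X$ is observed and also multiplies the signal. To our knowledge, the exact low-degree risk at growing degree was open for (1), as was the sharp estimation threshold at polynomial sparsity.

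Our proof does not rely on these results, but several of its ingredients are familiar. Removing one column is the cavity method. Hermite expansion in the Gaussian variables underlies [25, 26]. The small influence of a typical coordinate on a polynomial of degree $o(N)$ is exploited, for instance, in [15]. The achievability proof is a leave-one-out version of polynomial AMP [3, 19].

## 3 Main results

### 3.1 Definitions

The entries of $\theta^\star$ are i.i.d. with law $\pi$ and independent of $(X,z)$. We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor, and $\|h\|_2=(\mathbb E\|h\|^2)^{1/2}$.

**Definition 1.** Let $V_D$ be the space of real polynomials of total degree at most $D$ in the entries of $(X,y)$. The *degree-$D$ risk* is
$$\mathsf R_D=\inf_{f\in V_D^N}\frac1N\,\mathbb E\|f(X,y)-\theta^\star\|^2 .$$
The coefficients of $f$ may depend on $\pi,\sigma,n,N$.

**Definition 2.** Let $\tau_{\rm AMP}^2(\delta)$ be the largest solution of (2), and set $R_{\rm AMP}(\delta)=\mathrm{mmse}(\tau^2_{\rm AMP}(\delta))$.

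The iteration $\tau^2_{t+1}=\sigma^2+\mathrm{mmse}(\tau_t^2)/\delta$, started at $\tau_0^2=\sigma^2+\mathrm{Var}(\Theta)/\delta$, decreases to $\tau^2_{\rm AMP}$. The function $R_{\rm AMP}$ is non-increasing. It therefore equals its right limit $R_{\rm AMP}(\delta+)$ outside a countable set of $\delta$.

### 3.2 Results

The first theorem is non-asymptotic. It says that polynomials cannot cross a noise level $\tau^2$ at which the right side of (2) exceeds the left side.

**Theorem 1.** *Let $\pi$ be supported on $[-K,K]$, with $v=\mathbb E\Theta^2>0$. Fix $\tau>0$ and $\varepsilon\in(0,1)$, and put*
$$R=\Big(\sqrt{\mathrm{mmse}(\tau^2)}-\varepsilon\sqrt v\Big)_+^2 .$$
*Assume that*
$$(1+\varepsilon)\tau^2\le\sigma^2+\frac Nn R, \tag{3}$$
$$D\le\frac{\varepsilon^3}{200}\min\Big\{\frac{n}{(1+K^2/\tau^2)^2},\ \frac{Nv}{K^2}\Big\}. \tag{4}$$
*Then, for all $f\in V_D^N$ and $g\in V_D$,*
$$\mathbb E\|f-g\,\theta^\star\|^2\ge NR\;\mathbb E g^2. \tag{5}$$
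*In particular, $\mathsf R_D\ge R$.*

Inequality (5) bounds the risk of the rational estimator $f/g$ under the law reweighted by $g^2$. This stronger form is what makes the induction close.

The next result is not restricted to estimating $\theta^\star_j$ itself. Every low-degree statistic is matched, in conditional mean and variance, by a statistic of the single observation $\theta_j^\star+\tau Z$.

**Theorem 2.** *Under the assumptions of Theorem 1, for each $j$ and each $f\in V_D$ there is a univariate polynomial $\varphi$ such that, for all $|x|\le K$ and $a\in\mathbb R$,*
$$\|\varphi(x+\tau Z)-a\|_2\le\|f_x-a\|_2+\frac\varepsilon4\|f_x\|_2 .$$
*Here $f_x$ denotes the random variable $f(X,y)$ with $\theta^\star_j$ set to $x$.*

Taking $a=h(x)$ gives a lower bound for estimating any function $h(\theta^\star_j)$, such as the support indicator. Theorems 1 and 2 are proved in Section 5.3.

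**Theorem 3.** *Fix $\pi$ with finite variance and $\sigma\ge0$, and let $n/N\to\delta\in(0,\infty)$.*

*(a) For every $\varepsilon>0$ there is $c>0$ such that $\liminf_N\mathsf R_{\lfloor cN\rfloor}\ge R_{\rm AMP}(\delta+)-\varepsilon$.*

*(b) If $\pi$ has bounded support and $\sigma>0$, then for every $\varepsilon>0$ there is a constant $D$ such that $\limsup_N\mathsf R_D\le R_{\rm AMP}(\delta)+\varepsilon$.*

*Hence, under the assumptions of (b) and for all $\delta$ outside a countable set,*
$$\mathsf R_{D_N}\to R_{\rm AMP}(\delta)\qquad\text{whenever } D_N\to\infty \text{ and } D_N/N\to0 .$$

Part (a) is proved in Appendix C.1 and part (b) in Appendix D.

**Remark.** These are unconditional theorems about polynomials. They are not lower bounds for all polynomial-time algorithms. For discrete priors and zero or exponentially small noise, lattice reduction does better [14].

## 4 Applications

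### 4.1 Worst-case risk over sparse balls

Let $\mathcal D$ be one of the balls
$$\mathcal F_0(s)=\{\theta:\|\theta\|_0\le sN\},\qquad \mathcal F_p(\xi)=\Big\{\theta:\frac1N\sum_j|\theta_j|^p\le\xi^p\Big\},$$
where $\|\theta\|_0$ counts nonzero entries and $s,p,\xi>0$. Let $\mathcal P$ be the set of finitely supported priors with $\mathbb P(\Theta\ne0)\le s$, respectively $\mathbb E|\Theta|^p\le\xi^p$. The function $M(\tau^2)=\sup_{\pi\in\mathcal P}\mathrm{mmse}_\pi(\tau^2)$ is the scalar minimax risk of [8]. Define
$$\tau_c^2=\sup\{\tau^2:\tau^2\le\sigma^2+M(\tau^2)/\delta\},\qquad R_c=\delta(\tau_c^2-\sigma^2)\in[0,\infty].$$

**Corollary 4.** *Let $\sigma>0$ and $n/N\to\delta$. For every $R_0<R_c$ there are $K,c>0$ such that, for large $N$, every $f\in V^N_{\lfloor cN\rfloor}$ satisfies*
$$\sup_{\theta^\star\in\mathcal D\cap[-K,K]^N}\frac1N\,\mathbb E_{\theta^\star}\|f-\theta^\star\|^2\ge R_0 .$$
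*Conversely, $R_{\rm AMP}(\delta)\le R_c$ for every $\pi\in\mathcal P$.*

The proof is in Appendix C.2. For $\mathcal F_0(s)$, scaling gives $M(\tau^2)=M_0(s)\tau^2$, so
$$R_c=\frac{\sigma^2M_0(s)}{1-M_0(s)/\delta}\ \text{ if }\delta>M_0(s),\qquad R_c=\infty\ \text{ otherwise.}$$

The minimax risk of the Lasso has the same form, with $M_0(s)$ replaced by the minimax risk $M_{\rm soft}(s)$ of soft thresholding [11]. The Donoho–Tanner curve, which is the critical sparsity in [18], is $\delta=M_{\rm soft}(s)$. The curve $\delta=M_0(s)$ was identified in [9] as the phase transition of AMP with the minimax denoiser. Corollary 4 shows that polynomials of degree $o(N)$ cannot improve on it.

As $s\to0$, both $M_0(s)$ and $M_{\rm soft}(s)$ are asymptotic to $2s\log(1/s)$ [8]. For very sparse signals, the Lasso threshold is therefore optimal to first order against these polynomials.

### 4.2 Sublinear sparsity

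Theorem 1 allows the prior to depend on $N$. Consider the model $y=G\beta+\sigma z$, where the $G_{ij}$ are i.i.d. $\mathcal N(0,1)$ and the $\beta_j$ are i.i.d. Bernoulli$(k/N)$, with $k\ge1$. Put $L=\log(N/k)$. The noise level may depend on $N$.

**Corollary 5.** *For all $a,\varepsilon\in(0,1)$ there is $c>0$ such that the following holds when $N/k$ is large enough. If*
$$n\le2(1-a)(k+\sigma^2)L,$$
*then every polynomial estimator $f$ of degree at most $ck/L$ satisfies $\mathbb E\|f-\beta\|^2\ge(1-\varepsilon)k$.*

*Conversely, if $L\to\infty$, $k/L\to\infty$ and $n\ge2(1+a)(k+\sigma^2)L$, then thresholding $G^{\sf T}y$ has risk $o(k)$.*

The proof is in Appendix C.3. The zero estimator has risk $k$, so below the threshold these polynomials gain essentially nothing from the data. The result covers $k=N^\alpha$ for every $\alpha\in(0,1)$. By contrast, in the high signal-to-noise regime of [24], about $2kL/\log(1+k/\sigma^2)$ samples suffice without computational constraints.

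## 5 Proof strategy

Write $G=\sqrt n\,X$, with columns $G_j$. For $J\subseteq\{1,\dots,N\}$, *model $J$* has the response
$$y^J=\sigma z+n^{-1/2}\sum_{j\in J}\theta^\star_jG_j .$$
Let $V_d(J)$ be the space of formal polynomials of total degree at most $d$ in $(G_j)_{j\in J}$ and $y$, with $V_{-1}(J)=\{0\}$. Norms are computed by evaluating at $y=y^J$. When $\sigma=0$ they may be seminorms, which affects nothing below.

Let $\partial_i$ be the formal derivative in $y_i$, and write $\operatorname{div}C=\sum_i\partial_iC_i$. The feature of linear regression that we exploit is that $\partial_i$ maps $V_d(J)$ into $V_{d-1}(J)$.

**Definition 3.** Property $\mathsf H(J,d,r)$ holds if, for all $g,f_j\in V_d(J)$,
$$\sigma^2\|g\|_2^2+\frac1n\sum_{j\in J}\|f_j-\theta_j^\star g\|_2^2\ge r\,\|g\|_2^2 .$$

### 5.1 From estimation error to effective noise

If polynomials cannot estimate $\theta^\star$, then their derivatives in $y$ obey the same bounds as if $y$ contained independent Gaussian noise of variance $r$.

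**Proposition 6.** *If $\mathsf H(J,d-1,r)$ holds with $r>0$, then for all $C\in V_d(J)^n$ and $h\in V_d(J)$,*
$$\|\operatorname{div}C\|_2^2\le\frac{n+d}r\|C\|_2^2,\qquad\sum_i\|\partial_ih\|_2^2\le\frac dr\|h\|_2^2 .$$

The proof is in Appendix A.

### 5.2 From effective noise to a scalar observation

Conversely, such derivative bounds limit what one more column reveals about its coefficient.

**Proposition 7.** *Assume (4), and put $\gamma=(1-\varepsilon/4)/\tau^2$. Let $d\le D$, $j\in J$ and $J'=J\setminus\{j\}$. Suppose that, for all $C\in V_d(J')^n$ and $h\in V_d(J')$,*
$$\|\operatorname{div}C\|_2^2\le n\gamma\|C\|_2^2,\qquad\sum_i\|\partial_ih\|_2^2\le D\gamma\|h\|_2^2. \tag{6}$$
*Let $f\in V_d(J)$, and let $u$ be any function of $z$ and $(\theta_l^\star,G_l)_{l\in J'}$ with $\|u\|_2=1$. Then there is a univariate polynomial $\varphi$ such that, for all $|x|\le K$ and $a\in\mathbb R$,*
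$$\|\varphi(x+\tau Z)-a\|_2\le\|f_x-au\|_2+\frac\varepsilon4\|f_x\|_2. \tag{7}$$

The proof is in Appendix B.

### 5.3 Proof of Theorems 1 and 2

Put $r=(1+\varepsilon)\tau^2$, $m=\mathrm{mmse}(\tau^2)$ and $\eta=\varepsilon/4$. We prove by induction on $d=-1,0,\dots,D$ that, whenever $|J|\ge N-D+d$,
$$\sum_{j\in J}\|f_j-\theta^\star_jg\|_2^2\ge NR\,\|g\|_2^2\qquad\text{for all }g,f_j\in V_d(J). \tag{8}$$
By (3), this implies $\mathsf H(J,d,r)$. The case $d=-1$ is trivial, and the case $d=D$ is Theorem 1.

Let $d\ge0$ and $j\in J$. By induction, $\mathsf H(J\setminus\{j\},d-1,r)$ holds. Condition (4) gives
$$1+D/n\le1+\varepsilon/2\le(1+\varepsilon)(1-\varepsilon/4),$$
so Proposition 6 yields (6), and Proposition 7 applies. For $d=D$ and $u=1$, this is Theorem 2.

Take $a=x$ in (7), and take the $L^2(\pi)$ norm in $x$. The left side is at least $\sqrt m$. By homogeneity, for every square-integrable $u$ that does not depend on $(\theta_j^\star,G_j)$,
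$$\sqrt m\,\|u\|_2\le(1+\eta)\|f_j-\theta_j^\star u\|_2+\eta\sqrt v\,\|u\|_2. \tag{9}$$

Now let $\|g\|_2=1$, and let $g_j$ be the average of $g$ over $(\theta^\star_j,G_j)$. Given $z$, the function $g$ is a sum of terms that each depend on at most $d$ of the independent pairs $(\theta_l^\star,G_l)$. Fact (T4) of Appendix E therefore gives
$$\sum_{j\in J}\|g-g_j\|_2^2\le D .$$
Apply (9) with $u=g_j$. Since $|\theta_j^\star|\le K$, $\sqrt m\le K$ and $\|g_j\|_2\le1$,
$$\sqrt m\le(1+\eta)\|f_j-\theta_j^\star g\|_2+(2+\eta)K\|g-g_j\|_2+\eta\sqrt v .$$

Let $E$ be the left side of (8). Take the $\ell_2$ norm over $j\in J$, and use $\sqrt{|J|m}\ge\sqrt{Nm}-K\sqrt D$. This gives
$$(1+\eta)\sqrt E\ge\sqrt{Nm}-4K\sqrt D-\eta\sqrt{Nv}.$$
The right side is at most $\sqrt{Nv}$, so dividing by $1+\eta$ costs at most $\eta\sqrt{Nv}$. Also, (4) gives $4K\sqrt D\le\frac\varepsilon2\sqrt{Nv}$. Hence $\sqrt E\ge\sqrt{Nm}-\varepsilon\sqrt{Nv}$, which is (8). ∎

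The errors do not accumulate over the $D$ steps, because the slack in (3) absorbs them at each step.

## Appendix A: Study of the rows

*Proof of Proposition 6.* The case $d=0$ is trivial, so let $d\ge1$.

Given $\theta^\star$, an element of $V_d(J)$ is a polynomial of degree at most $d$ in the independent standard Gaussians $z_i$ and $G_{ij}$. Denote the derivatives in these variables by $\mathsf D_{i0}$ and $\mathsf D_{ij}$. By the chain rule,
$$\mathsf D_{i0}=\sigma\partial_i,\qquad\mathsf D_{ij}=\frac{\partial}{\partial G_{ij}}+\frac{\theta_j^\star}{\sqrt n}\,\partial_i, \tag{10}$$
where $\partial/\partial G_{ij}$ is the formal derivative at fixed $y$. It maps $V_d(J)$ into $V_{d-1}(J)$. Below, $\mu$ and $\nu$ range over $J\cup\{0\}$.

Let $g=\operatorname{div}C\in V_{d-1}(J)$ and $h_\mu=\sum_i\mathsf D_{i\mu}C_i$. By (10), we have $h_0=\sigma g$ and $h_j=(\theta^\star_jg-f_j)/\sqrt n$ for some $f_j\in V_{d-1}(J)$. The hypothesis gives
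$$S:=\sum_\mu\|h_\mu\|_2^2\ge r\|g\|_2^2 .$$

To bound $S$ from above, integrate by parts:
$$S=\sum_i\mathbb E\Big[C_i\sum_\mu\mathsf D_{i\mu}^*h_\mu\Big]\le\|C\|_2\Big(\sum_i\Big\|\sum_\mu\mathsf D^*_{i\mu}h_\mu\Big\|_2^2\Big)^{1/2}.$$
By (T2) applied in each row, and then (T1),
$$\sum_i\Big\|\sum_\mu\mathsf D^*_{i\mu}h_\mu\Big\|_2^2\le nS+\sum_\mu\sum_{i,\nu}\|\mathsf D_{i\nu}h_\mu\|_2^2\le(n+d)S .$$
Thus $S\le(n+d)\|C\|_2^2$, which proves the first bound.

For the second, apply the hypothesis with $g=\partial_ih$. By (10), $\sum_\mu\|\mathsf D_{i\mu}h\|_2^2\ge r\|\partial_ih\|_2^2$. Sum over $i$ and use (T1). ∎

## Appendix B: Study of a single column

*Proof of Proposition 7.* Write $w=G_j$. Let $\mathcal H$ be the space of polynomials of degree at most $d$ in $w$, $(G_l)_{l\in J'}$ and $y$, evaluated at $y=y^{J'}$. Then $w$ is independent of the other arguments and of $u$.

For $h\in\mathcal H$, let $c_k(h)=\mathbb E_w\nabla_w^kh$. This is a $k$-tensor with entries in $V_d(J')$. By (T3),
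$$\|h\|_2^2=\sum_{k\ge0}\frac{\|c_k(h)\|_2^2}{k!}.$$
We call the $k$-th Hermite component in $w$ *level $k$*. Since $\partial_i$ commutes with $c_k$, both bounds in (6) extend to $\mathcal H$.

Put $\rho^2=\gamma\tau^2=1-\varepsilon/4$. Let $T$ be the contraction that multiplies level $k$ by $\rho^k$.

**Step 1: the signal as an operator.** Let $t=x/\sqrt n$, and define operators on $\mathcal H$ by
$$A=\sum_i\frac{\partial}{\partial w_i}\partial_i,\qquad B=\sum_i\Big(w_i-\frac{\partial}{\partial w_i}\Big)\partial_i,\qquad\Delta=\sum_i\partial_i^2 .$$
When $\theta^\star_j=x$, we have $y^J=y^{J'}+tw$. Taylor's formula therefore gives $f_x=e^{t(A+B)}f$.

The commutator $[A,B]$ equals $\Delta$, which commutes with $A$ and $B$. Since $\mathcal H$ is finite-dimensional, the Baker–Campbell–Hausdorff formula gives
$$f_x=e^{tB}e^{t^2\Delta/2}\psi_x,\qquad\text{where }\psi_x:=e^{tA}f. \tag{11}$$

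**Step 2: the first two factors have little effect.** From (6), and from (T2) and (T1) for $B$,
$$\|\Delta h\|_2^2\le nD\gamma^2\|h\|_2^2,\qquad\|Bh\|_2^2\le(k+1)D\gamma\|h\|_2^2\ \text{ for $h$ of level }k. \tag{12}$$
Put
$$\alpha=\frac{K^2\gamma}2\sqrt{\frac Dn},\qquad\beta=K\sqrt{\frac{D\gamma}{n(1-\rho^2)}} .$$
By (4), $\alpha\le\varepsilon/28$ and $\beta\le\varepsilon/14$. The operator $t^2\Delta/2$ has norm at most $\alpha$.

The operator $B$ raises the level by one. On level $k$, the squared norm of $T(tB)^l/l!$ is thus at most
$$\rho^{2k}\binom{k+l}{l}(t^2D\gamma)^l\le\beta^{2l},$$
because $\binom{k+l}l\rho^{2k}(1-\rho^2)^l\le1$. Distinct levels have orthogonal images, so this operator has norm at most $\beta^l$ on $\mathcal H$.

By (11),
$$T(\psi_x-f_x)=T(e^{-tB}-I)e^{-t^2\Delta/2}f_x+T(e^{-t^2\Delta/2}-I)f_x .$$
Consequently
$$\|T(\psi_x-f_x)\|_2\le\Big(\frac{\beta e^\alpha}{1-\beta}+e^\alpha-1\Big)\|f_x\|_2\le2(\alpha+\beta)\|f_x\|_2\le\frac\varepsilon4\|f_x\|_2. \tag{13}$$

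**Step 3: the scalar statistic.** Define the polynomial $F(x)=\mathbb E[u\,\psi_x]$. For $k\ge1$,
$$F^{(k)}(x)=n^{-k/2}\,\mathbb E[u\,A^k\psi_x]=n^{-k/2}\,\mathbb E\Big[u\sum_{i_1,\dots,i_k}\partial_{i_1}\cdots\partial_{i_k}\,c_k(\psi_x)_{i_1\dots i_k}\Big].$$
Contract the indices one at a time. Each contraction is a divergence of vectors with entries in $V_d(J')$, so the first bound in (6) applies $k$ times. With the Cauchy–Schwarz inequality, this gives
$$F^{(k)}(x)^2\le\gamma^k\|c_k(\psi_x)\|_2^2 .$$
We also have $F(x)-a=\mathbb E[u\,(c_0(\psi_x)-au)]$.

Let $\varphi$ be the unique polynomial such that $\mathbb E\varphi(x+\tau Z)=F(x)$ for all $x$. By (T3) in one dimension,
$$\begin{aligned}\|\varphi(x+\tau Z)-a\|_2^2&=(F(x)-a)^2+\sum_{k\ge1}\frac{\tau^{2k}}{k!}F^{(k)}(x)^2\\&\le\|c_0(\psi_x)-au\|_2^2+\sum_{k\ge1}\frac{\rho^{2k}}{k!}\|c_k(\psi_x)\|_2^2=\|T\psi_x-au\|_2^2 .\end{aligned}$$
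Finally, $Tu=u$, so
$$T\psi_x-au=T(f_x-au)+T(\psi_x-f_x).$$
Together with (13), this proves (7). ∎

## Appendix C: Proofs of the asymptotic results

### C.1 Proof of Theorem 3(a)

Fix $\delta'>\delta$ with $R'=R_{\rm AMP}(\delta')>0$. If there is no such $\delta'$, there is nothing to prove. For $\tau=\tau_{\rm AMP}(\delta')$ we have $\mathrm{mmse}(\tau^2)=R'$ and the strict inequality $\tau^2<\sigma^2+R'/\delta$.

Let $\pi_K$ be $\pi$ conditioned on $[-K,K]$, and let $q=\pi([-K,K])$. The Bayes rule for $\pi_K$ takes values in $[-K,K]$. Using it under $\pi$ shows that
$$q\,\mathrm{mmse}_{\pi_K}(\tau^2)\ge R'-4\,\mathbb E[\Theta^2;|\Theta|>K].$$

Condition on $S=\{j:|\theta^\star_j|>K\}$, on $\theta^\star_S$ and on the columns $X_S$. The remaining $N'=N-|S|$ coefficients are i.i.d. with law $\pi_K$. An element of $V_D$ becomes a polynomial of degree at most $D$ in $X_{S^c}$ and $y-X_S\theta_S^\star$. Moreover, $N'/N\to q$ in probability.

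Take $K$ large, and then take the parameter $\varepsilon$ of Theorem 1 small. With probability tending to one, (3) holds for the conditioned model, and (4) holds for $D\le cN$ with some $c>0$. Theorem 1 then bounds $\liminf\mathsf R_{\lfloor cN\rfloor}$ below by a quantity arbitrarily close to $R'$. Choosing $\delta'$ close to $\delta$ completes the proof. ∎

### C.2 Proof of Corollary 4

For $\pi\in\mathcal P$, equation (2) gives $\tau_{\rm AMP}^2\le\sigma^2+M(\tau_{\rm AMP}^2)/\delta$. This proves the converse.

For the lower bound, we may assume $R_0\ge0$. The class $\mathcal P$ is closed under multiplying $\Theta$ by a constant in $(0,1]$, so $M(\tau^2)/\tau^2$ is non-increasing. Since $\sigma>0$, it follows that $\tau^2<\sigma^2+M(\tau^2)/\delta$ for every $\tau<\tau_c$. We can thus choose $\tau$ and $\pi\in\mathcal P$ with
$$\mathrm{mmse}_\pi(\tau^2)>\delta(\tau^2-\sigma^2)>R_0 .$$
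The mmse is concave in $\pi$. After mixing in a small atom at zero, these inequalities still hold and $\pi$ satisfies the constraint defining $\mathcal P$ strictly. Hoeffding's inequality then gives $\mathbb P(\theta^\star\notin\mathcal D)\le e^{-2c_1N}$ for some $c_1>0$.

Let $D=\lfloor cN\rfloor$ and $\ell(\theta)=N^{-1}\mathbb E_\theta\|f-\theta\|^2$. For small $c$ and large $N$, Theorem 1 gives $\mathbb E\,\ell(\theta^\star)\ge R_1$ for a constant $R_1>R_0$. The function $\ell$ is a nonnegative polynomial of degree at most $2D$. By (T5),
$$\mathbb E[\ell(\theta^\star);\theta^\star\notin\mathcal D]\le e^{-c_1N}\|\ell(\theta^\star)\|_2\le e^{-c_1N}C_\pi^{2D}\,\mathbb E\,\ell(\theta^\star).$$
For small $c$, the prefactor tends to zero. Hence $\ell\ge R_0$ at some point of $\mathcal D$ whose entries lie in the support of $\pi$. ∎

### C.3 Proof of Corollary 5

An estimator can ignore rows, so we may take $n=\lfloor2(1-a)(k+\sigma^2)L\rfloor$. The model is (1) with $\theta^\star=\sqrt n\,\beta$, so $K=\sqrt n$ and $v=nk/N$.

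Take $\tau^2=(1-a/2)(k+\sigma^2)$. Then $\lambda=n/\tau^2\le(2-a)L$. In the scalar problem, given that $\beta_j=1$, the posterior odds of $\beta_j=1$ are
$$\frac{k}{N-k}\exp\big(\lambda/2+\sqrt\lambda Z\big),$$
which tend to zero in probability as $L\to\infty$. The ratio $\mathrm{mmse}(\tau^2)/v$ is the expected posterior probability of $\beta_j=0$ given $\beta_j=1$. It therefore tends to one.

Apply Theorem 1 with parameter $\varepsilon_1=\min(a/8,\varepsilon/3)$. For large $L$ we have $NR/n\ge(1-3\varepsilon_1)k$. Condition (3) holds because $(1+\varepsilon_1)(1-a/2)\le1-3\varepsilon_1$. The minimum in (4) is at least $(1-a)k/(9L)$. This proves the lower bound.

For the converse, choose $b<1$ and $\kappa>0$ with $b^2(1+a)>1+\kappa$. Estimate $\beta_j$ by $\mathbf 1\{\langle G_j,y\rangle>bn\}$.

If $\beta_j=1$, then $\langle G_j,y\rangle/n\to1$ in probability. If $\beta_j=0$, then $\langle G_j,y\rangle$ is $\mathcal N(0,\|y\|^2)$ given $y$. Outside an event of probability $e^{-\Omega(k)}=o(k/N)$, we have $\|y\|^2\le(1+\kappa)n(k+\sigma^2)$. The false positive probability is therefore at most
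$$e^{-b^2(1+a)L/(1+\kappa)}+o(k/N)=o(k/N).$$
The expected number of errors is $o(k)$. ∎

## Appendix D: Polynomials that attain the AMP risk

*Proof of Theorem 3(b).* Given univariate polynomials $p_0,p_1,\dots$, define
$$R_0=\mathrm{Var}(\Theta),\qquad s_t^2=\sigma^2+R_t/\delta,\qquad R_{t+1}=\mathbb E\big(p_t(\Theta+s_tZ)-\Theta\big)^2 .$$
Polynomials are dense in $L^2$ of the law of $\Theta+s_tZ$, and the mmse is continuous. We can therefore choose them so that $R_t\le R_{\rm AMP}(\delta)+\varepsilon$ for some fixed $t$.

Let $I$ and $J$ be sets of *excluded* rows and columns, of bounded size. Starting from $m_j^0(I,J)=\mathbb E\Theta$, define
$$r_i^t(I,J)=y_i-\sum_{l\notin J}X_{il}\,m^t_l(I\cup\{i\},J),$$
$$h_j^t(I,J)=\sum_{i\notin I}X_{ij}\,r^t_i(I,J\cup\{j\}),\qquad m_j^{t+1}(I,J)=p_t\big(h_j^t(I,J)\big).$$
Coordinates with an excluded index are set to zero. These are polynomials of bounded degree. They involve neither the rows $I$ of $(X,y)$ nor the columns $J$ of $X$.

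Write $U\approx U'$ if $\|U-U'\|_2\to0$. By (T5), bounds and convergence in $L^2$ for these polynomials extend to all moments. We prove by induction on $t$ that, for all choices of excluded sets,
$$N^{-1}\|\theta^\star-m^t(I,J)\|^2\approx R_t,\qquad N^{-1/2}\big(m^t(I,J)-m^t(I',J')\big)\approx0. \tag{14}$$
The estimator $m^t(\emptyset,\emptyset)$ then proves the claim. The case $t=0$ is the law of large numbers.

*Rows.* Let $x_i$ be row $i$ of $X$. Then
$$r_i^t(I,J)=\sigma z_i+\langle x_i,\theta^\star-m^t(I\cup\{i\},J)\rangle,$$
and the vector paired with $x_i$ is independent of $(x_i,z_i)$. By (14), changing the excluded sets changes $r_i^t$ by $o(1)$ in $L^2$.

For $i\ne i'$, we may exclude both rows from $m^t$. Then $r_i^t$ and $r_{i'}^t$ become conditionally independent centered Gaussians, with variance converging to $s_t^2$. By exchangeability,
$$n^{-1}\|r^t(I,J)\|^2\approx s_t^2,\qquad n^{-1/2}\big(r^t(I,J)-r^t(I',J')\big)\approx0. \tag{15}$$

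*Columns.* Fix $j$, and let $r=r^t(I,J\cup\{j\})$. Let $r'$ be the same polynomial evaluated at $y-\theta_j^\star X_j$.

Property $\mathsf H$ always holds with effective noise $\sigma^2$. Proposition 6 therefore gives (6) with $\gamma=2/\sigma^2$ for large $n$. Since the degree is bounded, (11) and (12) give
$$\|f_x-\psi_x\|_2=O(n^{-1/2})\,\|\psi_x\|_2 .$$

For $f=r_i$ we have $Af=0$, and hence $n^{-1/2}(r-r')\approx0$. For $f=h_j^t$, use that $\partial_ir_i=1$ for $i\notin I$. This gives $\psi_x=\langle X_j,r'\rangle+x(1-|I|/n)$, so
$$h_j^t(I,J)\approx\theta_j^\star+\langle X_j,r'\rangle .$$
The vector $r'$ is independent of $(\theta_j^\star,X_j)$. By (15), changing the excluded sets changes $h_j^t$ by $o(1)$ in $L^2$.

For $j\ne l$, the same estimates let us replace $r'$ by $r^t(I,J\cup\{j,l\})$ evaluated at $y-\theta^\star_jX_j-\theta^\star_lX_l$. That vector is independent of both columns and both coefficients. Thus $(\theta_j^\star,h_j^t)$ and $(\theta_l^\star,h^t_l)$ converge, with all moments, to independent copies of $(\Theta,\Theta+s_tZ)$. Exchangeability gives (14) at step $t+1$. ∎

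## Appendix E: Toolbox

Let $\xi$ be a standard Gaussian vector. Write $\mathsf D_a=\partial/\partial\xi_a$, and let $\mathsf D_a^*=\xi_a-\mathsf D_a$ be its adjoint. Facts (T1)–(T3) hold for polynomials in $\xi$, whose coefficients may be random and independent of $\xi$ [21, Chapter 1].

**(T1)** If $h$ has degree at most $d$, then $\sum_a\|\mathsf D_ah\|_2^2\le d\|h\|_2^2$.

**(T2)** We have
$$\Big\|\sum_a\mathsf D_a^*u_a\Big\|_2^2=\sum_a\|u_a\|_2^2+\sum_{a,b}\mathbb E[\mathsf D_bu_a\,\mathsf D_au_b]\le\sum_a\|u_a\|_2^2+\sum_{a,b}\|\mathsf D_bu_a\|_2^2 .$$

**(T3)** We have $\|h\|_2^2=\sum_{k\ge0}\|\mathbb E_\xi\nabla^kh\|_2^2/k!$, and the $k$-th term is the squared norm of the $k$-th Hermite component.

**(T4)** Let $g$ be a sum of square-integrable functions that each depend on at most $d$ members of a family of independent variables. Let $g_j$ be its average over the $j$-th variable. Then $\sum_j\|g-g_j\|_2^2\le d\|g\|_2^2$. This follows from the Hoeffding decomposition [22, Chapter 8].

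**(T5)** If $\pi$ has finite support, every polynomial $\ell$ of degree $d$ in i.i.d. variables with law $\pi$ satisfies $\|\ell\|_2\le C_\pi^{d}\,\mathbb E|\ell|$ [22, Chapter 10]. For polynomials of bounded degree in independent variables that are Gaussian or have a fixed bounded law, all $L^q$ norms with $1\le q<\infty$ are equivalent, uniformly in the number of variables [20].
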